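\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\Ent}{\mathop{\rm Ent}\nolimits}

\title[Entropy dissipation and the quenched invariance principle]{An entropy dissipation approach to the quenched invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study random walks in doubly stochastic, space-time ergodic environments through an entropy dissipation inequality. Under first moment conditions on the rates and on their inverses, and the $H_{-1}$ condition on the drift, we prove the quenched invariance principle in every dimension and a local limit theorem in total variation.
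\end{abstract}

\maketitle

\section{Introduction}

The random walk among random conductances is the basic model of diffusion in a disordered medium. Suppose that the conductances are stationary and ergodic, and that both they and their inverses have finite mean. After averaging over the environment, the rescaled walk then converges to a nondegenerate Brownian motion \cite{KV,DFGW}. The quenched invariance principle asserts that this convergence takes place in almost every single environment, for the walk started at a prescribed site.

Whether the same two moments suffice for the quenched statement is a long-standing question, see \cite{Bi,BS,BCKW}. The answer is positive in dimensions one and two \cite{Bi} and for diffusions in a periodic potential \cite{BM}, while moments of order below one are not enough \cite{BBT}. For general ergodic conductances in dimension $d\ge3$, the results we know of require moments of order $p$ for the conductances and $q$ for their inverses, with $1/p+1/q<2/d$ \cite{ADS} or $1/p+1/q<2/(d-1)$ \cite{BS}. They rest on a pointwise bound for the corrector, which can fail beyond the latter range \cite{BCKW}. There are similar gaps for walks with long jumps \cite{BCKW}, for time dependent conductances \cite{ACDS,BR,BP}, and for walks with a divergence free drift \cite{KT,To}.

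Here we answer the question affirmatively, by a theorem that covers all these models at once. The approach is suggested by the work of Basile, Benedetto and Bertini \cite{BBB} on linear Boltzmann equations. They base the analysis on an entropy dissipation inequality, in which the transport term does not appear, and they control the currents by duality with the dissipation. As a result their diffusive limit needs only an entropy bound on the initial datum, in place of the usual $L^2$ bound. This suits degenerate environments, where good pointwise bounds on the heat kernel are not available.

The law $p_t$ of a walk on $\bb Z^d$ with doubly stochastic rates $w_t(x,y)$ solves
\begin{equation}\label{fwd}
\partial_t p_t(y)=\sum_x w_t(x,y)\big[p_t(x)-p_t(y)\big].
\end{equation}
The antisymmetric part of $w$ plays the role of the transport. If $s$ is the symmetric part, the Shannon entropy $H(t)=-\sum_x p_t(x)\log p_t(x)$ satisfies
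\begin{equation}\label{EDI}
H(r)+\int_r^t\!\de u\,\mc E_u\le H(t),\qquad
\mc E_u:=\sum_{x,y}s_u(x,y)\Big[\sqrt{p_u(x)}-\sqrt{p_u(y)}\Big]^2 .
\end{equation}
On the macroscopic scale a Dirac mass has unbounded entropy, so the entropy bound cannot be assumed and has to be produced by the dynamics. We show that \eqref{EDI} yields $H(t)=\frac d2\log t+O(1)$ in almost every environment. The reason is that the duality estimates involve the coefficients only through their integrals against $p_t$. These are averages along the trajectory, and for them the ergodic theorem asks for a single moment.

Several other ingredients are known. The coupled estimate of entropy and displacement is due to Nash \cite{Na}. It has been used in random media in \cite{Ba,BDKY} and, closest to our setting, by T\'oth \cite{To} for uniformly elliptic doubly stochastic walks. Nash inequalities for degenerate environments, under stronger moment conditions, are in \cite{MO}. We also use the forward-backward decomposition of \cite{LZ}, with a backward drift controlled by the entropy in the spirit of \cite{Fo}. The scheme that combines a corrector, sublinear on average, with a bound on the law of the walk goes back to \cite{BeBi}.

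\section{Entropy dissipation}

This section describes the model and derives the two-sided bound on the entropy. The dimension $d\ge1$ is arbitrary, $e$ always denotes a unit vector of $\bb Z^d$, and $B_r:=\{x\in\bb Z^d:|x|_\infty\le r\}$.

\subsection*{Doubly stochastic environments}
Let $(\Omega,\mc F,\bb P)$ be a probability space with a jointly measurable, measure preserving and ergodic action $(\tau_{t,x})$ of $\bb R\times\bb Z^d$. Static environments correspond to $\tau_{t,0}={\rm id}$. A function $f$ on $\Omega$ defines the \emph{site field} $f_t(x):=f(\tau_{t,x}\omega)$. A family of functions $(F^z)_{z\ne0}$ defines the \emph{bond field} $F_t(x,y):=F^{y-x}(\tau_{t,x}\omega)$. We set $\nabla f(x,y):=f(y)-f(x)$, and often drop the time index. By stationarity,
\begin{equation}\label{mt}
\bb E\sum_yF(0,y)=\bb E\sum_yF(y,0)
\end{equation}
whenever $F$ is nonnegative or $\bb E\sum_y|F(0,y)|<\infty$.

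The jump rates are a bond field $w\ge0$. Its symmetric part, the total rate, and the local drift are
\[
s(x,y):=\frac{w(x,y)+w(y,x)}2,\quad \lambda(x):=\sum_yw(x,y),\quad V(x):=\sum_yw(x,y)(y-x).
\]
For a scalar or vector valued bond field $F$ we write
\[
\|F\|^2:=\bb E\sum_ys(0,y)|F(0,y)|^2,\qquad \dv F(x):=\sum_ys(x,y)F(x,y).
\]
Finally, $T^e:=\inf\{r>0:\int_{-r}^0\de u\,s_u(0,e)\ge1\}$ is the time needed by the bond $(0,e)$ to accumulate a unit of conductance. The following conditions are in force throughout.

\begin{assumption}\label{ass}$\phantom{i}$
\begin{itemize}
\item[(i)] The rates are doubly stochastic: $\sum_yw(0,y)=\sum_yw(y,0)$ a.s.
\item[(ii)] $\bb E\sum_y|y|^2w(0,y)<\infty$.
\item[(iii)] The drift satisfies the $H_{-1}$ condition: there is $C$ such that $|\bb E[Vf]|\le C\|\nabla f\|$ for all bounded $f\colon\Omega\to\bb R$.
\item[(iv)] At least one of the following holds:
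\begin{itemize}
\item[(a)] $\bb E[1/s(0,e)]<\infty$ for every $e$;
\item[(b)] $\bb E[(1+\lambda)(T^e)^2]<\infty$ for every $e$.
\end{itemize}
\end{itemize}
\end{assumption}

Note that $w\le2s$ and $\sum_ys(x,y)=\lambda(x)$. If $F$ is antisymmetric, $\|F\|<\infty$, and $f$ is bounded, then \eqref{mt} gives
\begin{equation}\label{ibp}
\bb E[f\dv F]=-\tfrac12\,\bb E\sum_ys(0,y)F(0,y)\nabla f(0,y).
\end{equation}
By the Riesz theorem, (iii) is therefore equivalent to the existence of an antisymmetric $\bb R^d$-valued bond field $\theta$ with
\begin{equation}\label{theta}
V=\dv\theta,\qquad\|\theta\|<\infty .
\end{equation}
For symmetric rates (i) is trivial, and (iii) follows from (ii) by taking $\theta(x,y)=y-x$. We shall use the truncation
\[
\theta^K(x,y):=\theta(x,y)\,\mathbf 1\{|\theta(x,y)|+\lambda(x)+\lambda(y)\le K\},
\]
which is antisymmetric and satisfies $\|\theta-\theta^K\|\to0$ as $K\to\infty$.

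Let $P^\omega$, with expectation $E^\omega$, be the law of the walk $(X_t)_{t\ge0}$ with rates $w$ and $X_0=0$. Set $p_t(x):=P^\omega(X_t=x)$, and let $\omega_t:=\tau_{t,X_t}\omega$ be the environment seen from the walker. The next statement is proved in Appendix \ref{appA}.

\begin{proposition}\label{basic}
The walk does not explode, and $(\omega_t)$ with initial law $\bb P$ is a stationary ergodic Markov process. For $\bb P$-a.e.\ $\omega$ and all $0\le r\le t$, the quantities $E^\omega\sup_{u\le t}|X_u|$ and $H(t)$ are finite and \eqref{EDI} holds. In particular $H$ is nondecreasing.
\end{proposition}

We use three classical ergodic theorems, due to Birkhoff, Dunford--Schwartz and Tempelman, see \cite{Kr}. They state that, for $f\in L^1(\bb P)$ and $\bb P$-a.e.\ $\omega$,
\begin{align}
&\lim_{t\to\infty}\frac1t\int_0^t\!\de r\,f(\omega_r)=\bb Ef\qquad P^\omega\text{-a.s.},\label{erg1}\\
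&\lim_{t\to\infty}\frac1t\int_0^t\!\de r\sum_xp_r(x)f_r(x)=\bb Ef,\label{erg2}\\
&\lim_{n\to\infty}\frac1{|B_{Rn}|}\int_{t_1}^{t_2}\!\de t\sum_{x\in B_{Rn}}f_{n^2t}(x)=(t_2-t_1)\,\bb Ef\label{erg3}
\end{align}
for all $R>0$ and $0\le t_1<t_2$. They will be applied to countably many functions, and $\omega$ is taken outside the resulting null set. Unless stated otherwise, constants $C$ may depend on $\omega$, but not on $t$ or on the scaling parameter $n$.

\subsection*{Entropy bounds}
We first explain the mechanism under alternative (a). Set $|\nabla p|_1:=\sum_{x,e}|p(x+e)-p(x)|$. Jensen's inequality and the $\ell^1$ Sobolev inequality on $\bb Z^d$ give, for any probability $p$ with entropy $H$,
\begin{equation}\label{sob}
\exp\{-H/d\}\le\|p\|_{\ell^{d/(d-1)}}\le C_d\,|\nabla p|_1 ,
\end{equation}
where $C_d$ depends only on $d$. By Cauchy--Schwarz, $|\nabla p_t|_1^2\le4\,\mc E_t\,E^\omega\nu(\omega_t)$ with $\nu:=\sum_e1/s(0,e)$. Hence $\exp\{2H/d\}$ grows at a rate at least proportional to $1/E^\omega\nu(\omega_t)$. By \eqref{erg2} the denominator is bounded on average, so the growth is at least linear. The precise result is the following.

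\begin{theorem}\label{t:ent}
For $\bb P$-a.e.\ $\omega$ there is $C$ such that, for all $t\ge1$,
\begin{equation}\label{nash}
\Big|H(t)-\frac d2\log t\Big|\le C,\qquad E^\omega\sup_{r\le t}|X_r|\le C\sqrt t,\qquad\int_t^{2t}\!\de r\,|\nabla p_r|_1\le C\sqrt t .
\end{equation}
Moreover, for each $\ve>0$ there is $\delta>0$ such that
\begin{equation}\label{ui}
t\ge1,\quad A\subset\bb Z^d,\quad|A|\le\delta\,t^{d/2}\quad\Longrightarrow\quad p_t(A)\le\ve .
\end{equation}
\end{theorem}

The dissipation enters through a duality bound. Given a symmetric bond field $\alpha\ge0$ with $\|\alpha\|<\infty$, set
\[
A_\alpha(t):=\int_0^t\!\de r\sum_{x,y}p_r(x)s_r(x,y)\alpha_r(x,y)^2 .
\]
By \eqref{erg2}, $A_\alpha(t)/t\to\|\alpha\|^2$, so that $A_\alpha(t)\le Ct$ for $t\ge1$. Write $|a-b|=|\sqrt a-\sqrt b|(\sqrt a+\sqrt b)$. Cauchy--Schwarz and \eqref{EDI} then yield
\begin{equation}\label{dual}
\int_{t_0}^{t_1}\!\de r\sum_{x,y}s_r\,\alpha_r\,|\nabla p_r|(x,y)\le2\,A_\alpha(t_1)^{1/2}\big[H(t_1)-H(t_0)\big]^{1/2}.
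\end{equation}

\begin{lemma}\label{l:grad}
For $\bb P$-a.e.\ $\omega$ and all $t\ge1$,
\[
\int_t^{2t}\!\de r\,|\nabla p_r|_1\le C\sqrt t\,\big[1+H(3t)-H(t)\big]^{1/2}.
\]
\end{lemma}

\begin{proof}
Under (a), apply \eqref{dual} with $\alpha=1/s$ on nearest neighbor bonds and $\alpha=0$ elsewhere.

Assume (b). Given a time $r$ and a bond $(x,y)$ with $y=x+e$, let $r^+$ be the first time at which $\int_r^{r^+}\de u\,s_u(x,y)=1$. The variables $r^+-r$ and $T^e$ have the same law, since both exceed $v$ with probability $\bb P(\int_0^v\de u\,s_u(0,e)<1)$. For a given $u$, the set $\{r:r\le u<r^+\}$ is an interval of length $T^e_u(x)$. Let $f$ be absolutely continuous in time. Comparing $\nabla f_r$ with $\nabla f_u$ and averaging with respect to $s_u(x,y)\de u$, we get
\begin{equation}\label{wait}
|\nabla f_r(x,y)|\le\int_r^{r^+}\!\de u\,\Big[s_u(x,y)|\nabla f_u(x,y)|+|\partial_uf_u(x)|+|\partial_uf_u(y)|\Big].
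\end{equation}

Set $\vartheta:=\sum_eT^e$ and $\alpha(x,y):=\vartheta(x)+\vartheta(y)$, so that $\|\alpha\|^2\le4\,\bb E[\lambda\vartheta^2]<\infty$. For $r\in[t,2t]$, apply \eqref{wait} to $f=p$ on the bonds with $r^+-r\le t$. By \eqref{fwd}, $|\partial_up_u(x)|\le2\sum_ys_u|\nabla p_u|(x,y)$. After integrating in $r$ and using Fubini's theorem, these bonds contribute at most
\[
C\int_t^{3t}\!\de u\sum_{x,y}s_u\,\alpha_u\,|\nabla p_u|(x,y),
\]
to which \eqref{dual} applies. On the remaining bonds we use $|\nabla p_r(x,y)|\le[p_r(x)+p_r(y)](r^+-r)/t$. As $r^+-r$ has finite mean, their contribution is bounded by a constant, by \eqref{erg2}.
\end{proof}

\begin{lemma}\label{l:max}
Let $F$ be an antisymmetric bond field with values in $\bb R^d$ and $\|F\|<\infty$. Set $Y^F_t:=\int_0^t\de r\,(\dv F)(\omega_r)$. For $\bb P$-a.e.\ $\omega$ and all $0\le t_0<t_1$,
\[
E^\omega\sup_{t\in[t_0,t_1]}|Y^F_t-Y^F_{t_0}|\le C_d\,A_{|F|}(t_1)^{1/2}\big[1+H(t_1)-H(t_0)\big]^{1/2}.
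\]
\end{lemma}

\begin{proof}
Let $S_t$ be the sum of $F_r(X_{r-},X_r)$ over the jump times $r\le t$. Put $\varrho_r(y):=p_r(y)/p_r(X_r)$ and
\begin{align*}
U_t&:=S_t-\int_0^t\!\de r\sum_yw_r(X_r,y)F_r(X_r,y),\\
\hat U_t&:=S_t-\int_0^t\!\de r\sum_yw_r(y,X_r)\varrho_r(y)F_r(y,X_r).
\end{align*}
Both processes have integrable variation on bounded intervals, and $U$ is a martingale.

We claim that $t\mapsto\hat U_{t_1}-\hat U_t$ is a martingale in reversed time. Let $r_1<r_2$, and let $G$ be a bounded function of $(X_u)_{u\ge r_2}$. Denote by $g_r(x)$ its expectation for the walk started from $x$ at time $r\le r_2$. By the Markov property,
\[
E^\omega\big[G\,(S_{r_2}-S_{r_1})\big]=\int_{r_1}^{r_2}\!\de r\sum_{x,y}p_r(y)w_r(y,x)F_r(y,x)g_r(x).
\]
For the integral term in $\hat U$ we obtain the same expression, restricted to the $x$ with $p_r(x)>0$. The restriction is immaterial. Indeed $\partial_rp_r(x)=0$ for a.e.\ $r$ with $p_r(x)=0$, and for these $r$ equation \eqref{fwd} gives $\sum_yp_r(y)w_r(y,x)=0$. This proves the claim.

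By the antisymmetry of $F$,
\begin{equation}\label{LZ}
2Y^F=\hat U-U-R,\qquad R_t:=\int_0^t\!\de r\sum_yw_r(y,X_r)\big[\varrho_r(y)-1\big]F_r(X_r,y).
\end{equation}
The quadratic variation of either martingale is the sum of $|F|^2$ over the jumps. Its mean up to time $t_1$ is at most $2A_{|F|}(t_1)$, and we bound both martingales by the Burkholder--Davis--Gundy inequality. The mean total variation of $R$ on $[t_0,t_1]$ is at most the left hand side of \eqref{dual} with $\alpha=|F|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ent}]
Set $h(t):=H(t)-\frac d2\log t$. By \eqref{sob}, the monotonicity of $H$, and Lemma \ref{l:grad},
\[
\exp\{-h(3t)/d\}\le C\Big[1+\frac d2\log3+h(3t)-h(t)\Big]^{1/2},\qquad t\ge1 .
\]
Thus either $h(3t)\ge h(t)$ or $h(3t)\ge-C$. Since $h$ is bounded below on $[1,3]$, it is bounded below on $[1,\infty)$.

Let $Q(t):=E^\omega\sup_{r\le t}|X_r|$. Comparing $p_t$ with the probability proportional to $\exp\{-|x|/(1+Q(t))\}$ gives
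\begin{equation}\label{HQ}
H(t)\le d\log(1+Q(t))+C_d .
\end{equation}
Together with the lower bound on $h$, this yields
\[
H(2t)-H(t)\le C+d\log\big(1+Q(2t)/\sqrt t\,\big),\qquad t\ge1 .
\]
By \eqref{theta}, $X=Z+Y^\theta$, where $Z$ is a martingale. By Assumption \ref{ass} (ii) and \eqref{erg2}, $E^\omega|Z_t|^2\le Ct$ for $t\ge1$. Doob's inequality and Lemma \ref{l:max} now give
\[
Q(2t)\le Q(t)+C\sqrt t\,\Big[1+\log\big(1+Q(2t)/\sqrt t\,\big)\Big]^{1/2}\le Q(t)+C\sqrt t+\tfrac1{10}Q(2t).
\]
Since $Q$ is finite and $10/(9\sqrt2)<1$, the sequence $2^{-k/2}Q(2^k)$ is bounded. As $Q$ is increasing, $Q(t)\le C\sqrt t$ for $t\ge1$. The other bounds in \eqref{nash} follow from \eqref{HQ} and Lemma \ref{l:grad}.

Finally, let $q_t$ be the probability proportional to $\exp\{-|x|/\sqrt t\}$. By \eqref{nash}, the relative entropy $\Ent(p_t|q_t)$ is bounded for $t\ge1$. Moreover $q_t(A)\le C|A|t^{-d/2}$. The entropy inequality $p_t(A)\log(1/q_t(A))\le\Ent(p_t|q_t)+\log2$ then gives \eqref{ui}.
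\end{proof}

\section{Diffusive limit}

By Theorem \ref{t:ent}, at every positive macroscopic time the law of the walk obeys an entropy bound of the kind that \cite{BBB} imposes on the initial datum. We now show that this is enough to pass to the limit. For real $n\ge1$ set $X^n_t:=X_{n^2t}/n$. The superscript $n$ denotes the same rescaling for other processes.

\begin{theorem}\label{t:main}
Under Assumption \ref{ass} there is a deterministic positive definite matrix $D$ such that the following holds for $\bb P$-a.e.\ $\omega$.
\begin{itemize}
\item[(i)] Under $P^\omega$, as $n\to\infty$, the process $X^n$ converges in law, in the Skorokhod topology, to a centered Brownian motion with covariance $D$.
\item[(ii)] If $\gamma_t$ is the centered Gaussian density with covariance $tD$, then
\[
\lim_{t\to\infty}\sum_x|p_t(x)-\gamma_t(x)|=0,\qquad\lim_{t\to\infty}\Big[H(t)+\int\!\de y\,\gamma_t\log\gamma_t\Big]=0 .
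\]
\end{itemize}
\end{theorem}

The matrix $D$ is expressed through a corrector, which is constructed in Appendix \ref{appB}.

\begin{proposition}\label{p:corr}
There are an antisymmetric $\bb R^d$-valued bond field $\xi$ with $\|\xi\|<\infty$, and a random function $\chi_t(x)$, locally absolutely continuous in $t$ and with $\chi_0(0)=0$, which have the following properties.
\begin{itemize}
\item[(i)] Almost surely, for a.e.\ $t$, we have $\nabla\chi_t=\xi_t$, and $\Phi_t(x):=x+\chi_t(x)$ solves
\begin{equation}\label{harm}
\partial_t\Phi+\mc L\Phi=0,\qquad\mc Lf(x):=\sum_yw_t(x,y)\nabla f(x,y).
\end{equation}
\item[(ii)] There are bounded functions $f^k\colon\Omega\to\bb R^d$ such that $\nabla f^k(0,e)\to\xi(0,e)$ in $L^1(\bb P)$ for every $e$.
\item[(iii)] The matrix $D:=\bb E\sum_yw(0,y)\,[y+\xi(0,y)]\otimes[y+\xi(0,y)]$ is positive definite.
\end{itemize}
\end{proposition}

By \eqref{harm}, $M_t:=\Phi_t(X_t)$ is the compensated sum of $y-x+\xi(x,y)$ over the jumps of the walk. We recall the martingale invariance principle \cite{He}: square integrable martingales converge to a Brownian motion with covariance $D$ if their predictable quadratic variations converge in probability to $tD$ and the Lindeberg condition holds. For $M^n$ both conditions follow from \eqref{erg1}. Hence, for a.e.\ $\omega$, $M^n$ converges to the Brownian motion in Theorem \ref{t:main}. In the same way $Z^n$ converges to a Brownian motion.

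It remains to compare $X^n$ with $M^n$, which we do in three steps. We first prove that $X^n$ is tight. Next we show that, at most sites, the corrector is close to its spatial average
\[
m_n(t):=\frac1{n|B_n|}\sum_{x\in B_n}\chi_{n^2t}(x).
\]
By \eqref{ui} the walk does not see the other sites. Finally we show that $m_n$ becomes constant in time, which is only an issue for dynamic environments.

\begin{lemma}\label{l:tight}
For $\bb P$-a.e.\ $\omega$, the laws of $X^n$ are tight as $n\to\infty$, and their limit points are supported on continuous paths.
\end{lemma}

\begin{proof}
Fix $0<\delta<T$. By \eqref{nash}, $E^\omega\sup_{t\le\delta}|X^n_t|\le C\sqrt\delta$ for large $n$. Since $Z^n$ converges, it is enough to control the modulus of continuity of $(Y^\theta)^n$ on $[\delta,T]$.

By \eqref{nash}, $H(n^2T)-H(n^2\delta)\le C_{\delta,T}$ for large $n$. Lemma \ref{l:max} then gives
\[
\varlimsup_{n\to\infty}\frac1nE^\omega\sup_{t\in[\delta,T]}\big|Y^{\theta-\theta^K}_{n^2t}-Y^{\theta-\theta^K}_{n^2\delta}\big|\le C_{\delta,T}\,\|\theta-\theta^K\|,
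\]
which vanishes as $K\to\infty$. We may thus replace $\theta$ by $\theta^K$, with $K\in\bb N$ fixed, and use \eqref{LZ} with $F=\theta^K$.

Consider a time interval of length $\eta n^2$. On it, the quadratic variations of $U$ and $\hat U$ are at most $K^2$ times the number of jumps made from sites where $\lambda\le K$. This number is stochastically dominated by a Poisson variable of mean $K\eta n^2$. By the Burkholder--Davis--Gundy inequality, the oscillations of $U$ and $\hat U$ on the interval have fourth moment at most $C_K(\eta^2n^4+\eta n^2)$. Cover $[\delta,T]$ by $\lceil T/\eta\rceil$ intervals of length $\eta<T$. The probability that $U^n$ or $\hat U^n$ oscillates by more than $\ve$ on one of them is at most $C_KT\ve^{-4}(\eta+n^{-2})$.

To deal with $R$, let
\[
\iota_r:=\sum_yw_r(y,X_r)\big[\sqrt{\varrho_r(y)}-1\big]^2,\qquad I_n:=\int_{n^2\delta}^{n^2T}\!\de r\,\iota_r .
\]
Then $E^\omega\iota_r\le\mc E_r$, so $E^\omega I_n\le C_{\delta,T}$ by \eqref{EDI}. From $|\varrho-1|\le(\sqrt\varrho-1)^2+2|\sqrt\varrho-1|$ and Cauchy--Schwarz we get $|\dot R_r|\le K\iota_r+2K^{3/2}\sqrt{\iota_r}$. The oscillation of $R^n$ on any subinterval of $[\delta,T]$ of length $\eta$ is therefore at most $KI_n/n+2K^{3/2}\sqrt{\eta I_n}$. We conclude by letting $n\to\infty$ and then $\eta\to0$.
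\end{proof}

\begin{lemma}\label{l:sub}
For $\bb P$-a.e.\ $\omega$ and all $R,T\ge1$,
\[
\lim_{n\to\infty}\frac1{n^d}\int_0^T\!\de t\sum_{x\in B_{Rn}}\Big|\frac{\chi_{n^2t}(x)}n-m_n(t)\Big|=0 .
\]
\end{lemma}

\begin{proof}
Let $g$ be a function on $\bb Z^d$ and $\bar g$ its average over $B_n$. The $\ell^1$ Poincar\'e inequality reads
\[
\sum_{x\in B_{Rn}}|g(x)-\bar g|\le C_R\,n\sum_{x\in B_{Rn}}\sum_e|\nabla g(x,x+e)| .
\]
Apply it to $g=\chi_{n^2t}-f^k_{n^2t}$. Since $f^k$ is bounded, \eqref{erg3} shows that the superior limit of the expression in the statement is at most $C_RT\sum_e\bb E|\xi(0,e)-\nabla f^k(0,e)|$. Now let $k\to\infty$.
\end{proof}

\begin{lemma}\label{l:drift}
For $\bb P$-a.e.\ $\omega$ the following holds. If, along a sequence $n\to\infty$, $m_n(t)\to c(t)\in\bb R^d$ for a.e.\ $t>0$, then $c$ is a.e.\ equal to a constant.
\end{lemma}

\begin{proof}
We observe the corrector on the larger scale $\ell:=Kn$, with $K\in\bb N$. Fix $e$. Choose $\Psi\in C^2_{\rm b}(\bb R^d)$ with $\Psi(y)=e\cdot y$ for $|y|\le2$, and $\zeta\in C^2(\bb R^d)$ supported in the unit ball with $\int\zeta=1$. Set
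\[
g_t(x):=\Psi\big(\Phi_t(x)/\ell\big),\qquad\kappa:=\sum_ys(0,y)\big[|y|^2+|\xi(0,y)|^2+|\theta(0,y)|^2\big].
\]
Then $\kappa\in L^1(\bb P)$. We claim that, for a.e.\ $t$,
\begin{equation}\label{claim}
\Big|\frac{\de}{\de t}\sum_x\zeta(x/\ell)g_t(x)\Big|\le\frac C{\ell^2}\sum_{x\in B_\ell}\kappa_t(x).
\end{equation}
In this proof constants do not depend on $K$.

By \eqref{harm} and Taylor's formula, $|\partial_tg+\mc Lg|\le C\kappa/\ell^2$. It thus suffices to bound
\[
\sum_x\zeta(x/\ell)\mc Lg(x)=\sum_yg(y)\sum_xw(x,y)\big[\zeta(x/\ell)-\zeta(y/\ell)\big],
\]
where we used that $w$ is doubly stochastic. Write $\zeta'$ for the gradient of $\zeta$, and replace the last bracket by $\zeta'(y/\ell)\cdot(x-y)/\ell$. The difference is at most $C|x-y|^2/\ell^2$, and it vanishes unless $x$ or $y$ lies in $B_\ell$. As $g$ is bounded, the resulting error is bounded by the right hand side of \eqref{claim}.

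Next, $\sum_xw(x,y)(x-y)=\dv\theta^*(y)$, where $\theta^*(y,x):=2(x-y)-\theta(y,x)$ is antisymmetric. With $J(y):=g(y)\zeta'(y/\ell)$, the remaining term is
\[
\frac1\ell\sum_yJ(y)\cdot\dv\theta^*(y)=-\frac1{2\ell}\sum_{x,y}s(x,y)\,\theta^*(x,y)\cdot\nabla J(x,y).
\]
We have $|\nabla J(x,y)|\le C(|x-y|+|\xi(x,y)|)/\ell$, and again $\nabla J(x,y)=0$ unless $x$ or $y$ lies in $B_\ell$. This proves \eqref{claim}.

Let $\Gamma_n(t):=\ell^{-d}\sum_x\zeta(x/\ell)g_{n^2t}(x)$. By \eqref{claim} and \eqref{erg3},
\[
\varlimsup_{n\to\infty}|\Gamma_n(t_2)-\Gamma_n(t_1)|\le CK^{-2}|t_2-t_1| .
\]
By Lemma \ref{l:sub}, along the given sequence $\Gamma_n$ converges in $L^1_{\rm loc}$ to $\Gamma(c(\cdot)/K)$, where $\Gamma(v):=\int\de y\,\zeta(y)\Psi(y+v)$. For $|v|\le1$ we have $\Gamma(v)=\Gamma(0)+e\cdot v$. Hence, for a.e.\ $(t_1,t_2)$ and all large $K$,
\[
\big|e\cdot[c(t_2)-c(t_1)]\big|\le CK^{-1}|t_2-t_1| .
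\]
Letting $K\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We begin with (i). By Lemma \ref{l:tight}, every diverging sequence has a subsequence along which $(X^n,M^n)$ converges in law to a pair $(X^\infty,M^\infty)$ of continuous processes. Both start from $0$, and $M^\infty$ is a Brownian motion with covariance $D$.

Fix $\ve,T>0$ and $R\ge1$. Let $A_{n,t}$ be the set of $x\in B_{Rn}$ such that $|\chi_{n^2t}(x)/n-m_n(t)|>\ve$. By Lemma \ref{l:sub}, $n^{-d}|A_{n,t}|\to0$ in Lebesgue measure on $[0,T]$. By \eqref{ui}, the same holds for $p_{n^2t}(A_{n,t})$. By \eqref{nash}, $p_{n^2t}(B_{Rn}^{\,c})\le C_T/R$ for $t\le T$. Since $M^n_t-X^n_t=\chi_{n^2t}(X_{n^2t})/n$ and $R$ is arbitrary,
\[
\lim_{n\to\infty}\int_0^T\!\de t\,P^\omega\big(|M^n_t-X^n_t-m_n(t)|>\ve\big)=0 .
\]

Along a further subsequence, $M^n_t-X^n_t-m_n(t)\to0$ in probability for a.e.\ $t$. Now $m_n(t)$ is not random under $P^\omega$, and $M^n_t-X^n_t$ converges in law. So for these $t$ the sequence $m_n(t)$ has a limit $c(t)$, and $M^\infty_t-X^\infty_t=c(t)$ almost surely. By Lemma \ref{l:drift}, $c$ is a.e.\ constant. By continuity of the paths, $M^\infty-X^\infty$ is constant, hence zero. This proves (i).

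We turn to (ii). Let $\rho^n_t(y):=n^dp_{n^2t}(\lfloor ny\rfloor)$ and $\mc S(\rho):=-\int\de y\,\rho\log\rho$. Then $\mc S(\rho^n_t)=H(n^2t)-d\log n$ is nondecreasing in $t$. By \eqref{nash}, the first moments of $\rho^n_t$ are bounded for $t\le2$, and the seminorms $|\rho^n_t|_{BV}\le n|\nabla p_{n^2t}|_1$ have bounded integral over $t\in[\frac12,2]$.

Given an interval $I\subset[\frac12,2]$, we can thus choose $t_n\in I$ so that $\rho^n_{t_n}$ is bounded in $BV(\bb R^d)$, hence in $L^{d/(d-1)}$. Along any subsequence with $t_n\to t_*$, these densities are precompact in $L^1$, and by (i) they converge to $\gamma_{t_*}$. For small $a>0$ we have $\rho|\log\rho|\le C_a(\rho^{1+a}+\rho^{1-a})$. The bounds on the $L^{d/(d-1)}$ norm and on the first moment make the right hand side uniformly integrable and tight. Therefore $\mc S(\rho^n_{t_n})\to\mc S(\gamma_{t_*})$. Taking $I=[1-\delta,1]$ and $I=[1,1+\delta]$, using the monotonicity in $t$, and letting $\delta\to0$, we obtain $\mc S(\rho^n_1)\to\mc S(\gamma_1)$. This is the second statement in (ii).

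For the first one we use a midpoint argument, like the one used for uniqueness in \cite{Gi,BBB}. Let $\bar\rho^n:=\frac12(\rho^n_1+\gamma_1)$. By Pinsker's inequality,
\[
\tfrac18\|\rho^n_1-\gamma_1\|_{L^1}^2\le\mc S(\bar\rho^n)-\tfrac12\mc S(\rho^n_1)-\tfrac12\mc S(\gamma_1).
\]
The functional $\mc S$ is weakly upper semicontinuous on sets with bounded first moment. This follows from $\mc S(\rho)=-\Ent(\rho|q)-\int\rho\log q$, with $q$ proportional to $\exp\{-|y|^{1/2}\}$. Since $\bar\rho^n\to\gamma_1$ weakly, the right hand side has nonpositive superior limit. Hence $\rho^n_1\to\gamma_1$ in $L^1$, which is the claim.
\end{proof}

\section{Specific examples}

We spell out Assumption \ref{ass} for three classes of models and compare with the earlier results. Their features can also be combined in a single environment.

\subsection{Random conductances}
Let $w$ be static and symmetric. Theorem \ref{t:main} holds in every dimension as soon as
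\begin{equation}\label{first}
\bb E\sum_y|y|^2w(0,y)<\infty,\qquad\bb E\big[1/w(0,e)\big]<\infty\quad\text{for every }e .
\end{equation}
For nearest neighbor conductances this is the case $p=q=1$ of the question in the Introduction, and by \cite{BBT} the two exponents cannot both be lowered. By the ergodic theorem, both $\int_0^t\de r\,\lambda(\omega_r)$ and the number of jumps up to time $t$ are asymptotic to $t\,\bb E\lambda$. The quenched invariance principle thus holds also for the constant speed walk and for the discrete time walk, with covariance $D/\bb E\lambda$.

As a case with unbounded range, consider long range percolation. All nearest neighbor bonds are open, and any other bond $\{x,y\}$ is open independently with probability of order $|x-y|^{-a}$. Condition \eqref{first} holds exactly when $a>d+2$. The quenched invariance principle is proved in \cite{BCKW} for $d\ge2$ and $a>2d$, and the interval $d+2<a\le2d$ is left open there.

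\subsection{Divergence free drifts}
Consider nearest neighbor rates
\[
w(x,x+e)=s(x,x+e)+\sum_{e'}h_{e,e'}(x)\ge0,
\]
where the site fields $h_{e,e'}$ form a stream tensor, that is,
\[
h_{e,e'}(x)=-h_{e',e}(x)=-h_{-e,e'}(x+e)=-h_{e,-e'}(x+e').
\]
These rates are doubly stochastic. Moreover $V=\dv\theta$ for the antisymmetric field
\[
\theta(x,x+e')=e'+\frac1{s(x,x+e')}\sum_ee\,h_{e,e'}(x).
\]
Theorem \ref{t:main} therefore holds provided that
\[
\bb E\Big[s(0,e')+\frac{1+h_{e,e'}(0)^2}{s(0,e')}\Big]<\infty\qquad\text{for all }e,e'.
\]
Suppose in particular that the environment is static and $s$ is bounded above and below. The condition is then $h\in L^2(\bb P)$. Under it, \cite{KT} proves the central limit theorem in probability with respect to the environment, while the quenched theorem of \cite{To} requires $h\in L^{2+\ve}(\bb P)$.

\subsection{Dynamic conductances}
Let $w$ be symmetric and time dependent. By alternative (a), condition \eqref{first} is again sufficient. For nearest neighbor jumps this was proved in \cite{BP} when $d=1$, whereas for $d\ge2$ the result of \cite{ACDS} needs moments whose order grows with $d$.

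Alternative (b) allows a bond to be closed for long periods, as in dynamical percolation. For bounded nearest neighbor conductances it reduces to $\bb E[(T^e)^2]<\infty$, in every dimension. The corresponding condition in \cite{BR} is a moment of $T^e$ of order larger than $4d$. We do not know whether the exponent two is optimal.

\appendix
\section{Entropy balance}\label{appA}

We prove Proposition \ref{basic}.

\smallskip\noindent\emph{Step 1. Construction of the walk.}
Almost surely $t\mapsto\lambda_t(x)$ is locally integrable for all $x$. Let $P_{r,t}(x,y)$ be the transition function of the minimal chain. It is the integral, over paths with finitely many jumps, of the product of the jump rates times $\exp\{-\int\de u\,\lambda_u(X_u)\}$. Reading the paths backwards gives the minimal chain with rates $w_{-t}(y,x)$, which has the same total rates by Assumption \ref{ass} (i). Hence $\sum_xP_{r,t}(x,y)\le1$.

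By stationarity, for $f\ge0$,
\begin{equation}\label{stat}
\bb E\sum_yP_{0,t}(0,y)f_t(y)=\bb E\Big[f_t(0)\sum_xP_{0,t}(x,0)\Big]\le\bb Ef .
\end{equation}
Taking $f=\lambda$ shows that the number of jumps in a bounded time interval has finite mean, so there is no explosion. Taking $f=1$ then gives $\sum_xP_{0,t}(x,0)=1$ a.s. Thus \eqref{stat} is an equality, and $(\omega_t)$ is stationary. Taking $f=\sum_y|y|w(0,y)$ gives $E^\omega\sup_{u\le t}|X_u|<\infty$ a.s., and $H(t)<\infty$ follows from \eqref{HQ}.

\smallskip\noindent\emph{Step 2. Ergodicity.}
Let $f$ be a bounded invariant function for $(\omega_t)$. For each $t\ge0$, almost surely $f_t(y)=f_0(x)$ whenever $P_{0,t}(x,y)>0$. Since $P_{0,t}(x,x)>0$, the function $f$ is invariant under time shifts. By Assumption \ref{ass} (iv), almost surely $\int_0^t\de u\,s_u(0,e)>0$ for some integer $t$, and then $P_{0,t}(0,e)+P_{0,t}(e,0)>0$. So $f$ is invariant under space shifts as well, and is therefore constant.

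\smallskip\noindent\emph{Step 3. The dissipation inequality.}
By Step 1, almost surely $\sum_xp_u(x)\lambda_u(x)$ is locally integrable in $u$. So $u\mapsto p_u$ is absolutely continuous in $\ell^1$, and the sums below converge absolutely for a.e.\ $u$. For $\delta\in(0,1]$ let
\[
\beta_\delta(a):=\int_0^a\!\de v\,[1+\log(v+\delta)],\qquad\psi_\delta(a):=\int_0^a\!\de v\,\frac v{v+\delta}.
\]
Both functions are Lipschitz on $[0,1]$ and vanish at $0$. The forward equation gives
\[
\frac{\de}{\de u}\sum_x\beta_\delta(p_u(x))=\sum_{x,y}w_u(x,y)\,p_u(x)\big[\beta_\delta'(p_u(y))-\beta_\delta'(p_u(x))\big].
\]
Since $w$ is doubly stochastic, $\sum_{x,y}w_u(x,y)[\psi_\delta(p_u(y))-\psi_\delta(p_u(x))]=0$. Subtracting this identity and integrating in time,
\[
\sum_x\big[\beta_\delta(p_r(x))-\beta_\delta(p_t(x))\big]=\int_r^t\!\de u\sum_{x,y}w_u(x,y)\int_{p_u(x)}^{p_u(y)}\!\de v\,\frac{v-p_u(x)}{v+\delta}.
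\]
Let $\delta\downarrow0$. By monotone convergence the left hand side tends to $H(t)-H(r)$. With $a=p_u(x)$ and $b=p_u(y)$, the inner integral is nonnegative and increases to $b-a-a\log(b/a)\ge(\sqrt a-\sqrt b)^2$. The last expression is symmetric in $x,y$, so $w$ can be replaced by $s$, and \eqref{EDI} follows.

\section{Construction of the corrector}\label{appB}

We prove Proposition \ref{p:corr}, by the resolvent approximation of \cite{KV}. For $k\in\bb N$ the function $V^k:=\dv\theta^k$ is bounded, and so is
\[
u^k(\omega):=\int_0^\infty\!\de t\,\exp\{-t/k\}\,E^\omega V^k(\omega_t).
\]
By the backward Kolmogorov equation, the site field $u^k$ is absolutely continuous in time and
\begin{equation}\label{res}
\partial_tu^k=u^k/k-V^k-\mc Lu^k .
\end{equation}
The right hand side is in $L^1(\bb P)$, so $\bb E[u^k\cdot\partial_tu^k]=0$ by stationarity. By \eqref{mt} and Assumption \ref{ass} (i), $\bb E[u^k\cdot\mc Lu^k]=-\frac12\|\nabla u^k\|^2$. Hence, by \eqref{ibp},
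\[
\tfrac1k\,\bb E|u^k|^2+\tfrac12\|\nabla u^k\|^2=\bb E[V^k\cdot u^k]\le\tfrac12\|\theta\|\,\|\nabla u^k\| .
\]
It follows that $\|\nabla u^k\|\le\|\theta\|$ and that $u^k/k\to0$ in $L^2(\bb P)$. By weak compactness and Mazur's lemma, there are finite convex combinations $f^k$ of $(u^l)_{l\ge k}$ and an antisymmetric bond field $\xi$ such that $\|\nabla f^k-\xi\|\to0$.

Let $\vartheta:=0$ under alternative (a), and $\vartheta:=\sum_eT^e$ otherwise. Then $\vartheta\in L^2(\bb P)$ and, for every bond field $F$,
\[
\bb E\Big[(1+\vartheta)\sum_ys(0,y)|F(0,y)|\Big]\le\bb E\big[\lambda(1+\vartheta)^2\big]^{1/2}\,\|F\| .
\]
Therefore \eqref{res} implies
\[
\partial_tf^k\longrightarrow G:=-\sum_yw(0,y)\big[y+\xi(0,y)\big]\qquad\text{in }L^1\big((1+\vartheta)\bb P\big).
\]

We claim that $\nabla f^k(0,e)$ is a Cauchy sequence in $L^1(\bb P)$. Put $f:=f^k-f^l$. Under (a), $\bb E|\nabla f(0,e)|\le\bb E[1/s(0,e)]^{1/2}\|\nabla f\|$. Under (b), take the expectation of \eqref{wait}. By stationarity in time and Fubini's theorem,
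\begin{align*}
\bb E|\nabla f(0,e)|&\le\bb E\Big[T^e\big(s(0,e)|\nabla f(0,e)|+|\partial_tf(0)|+|\partial_tf(e)|\big)\Big]\\
&\le C\|\nabla f\|+2\,\bb E\big[\vartheta\,|\partial_tf|\big].
\end{align*}
In both cases the claim follows.

Consequently $\nabla f^k(0,y)$ converges in $L^1(\bb P)$ for every $y$. The limit has mean zero and agrees with $\xi(0,y)$ on $\{s(0,y)>0\}$. We take it as the definition of $\xi(0,y)$ everywhere, which proves (ii). Set
\[
\chi_t(x):=\xi_0(0,x)+\int_0^t\!\de r\,G_r(x),
\]
with $\xi_0(0,0):=0$. This is the limit in $L^1(\bb P)$ of $f^k_t(x)-f^k_0(0)$. Hence $\nabla\chi_t=\xi_t$ a.s.\ for each $t$ and, by Fubini's theorem, almost surely for a.e.\ $t$. The identity $\partial_t\chi=G$ is \eqref{harm}, so (i) holds.

Finally, suppose that $v\cdot Dv=0$. Then $v\cdot\nabla\Phi=0$ on the bonds where $w>0$ and, by antisymmetry, on those where $s>0$. By \eqref{harm}, $v\cdot\Phi$ does not depend on time. By Assumption \ref{ass} (iv), $s_t(0,e)>0$ on a set of times of positive measure. It follows that $v\cdot[e+\xi_0(0,e)]=0$ almost surely. Taking the expectation gives $v\cdot e=0$ for every $e$, which proves (iii).

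\end{document}
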